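\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{step}{Step}
\newtheorem{rmk}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[A multi-well Allen-Cahn system and Brakke flow]{Convergence of a multi-well Allen-Cahn system to Brakke flow}
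\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the parabolic Allen-Cahn system on the flat $n$-torus with the quartic $N$-well potential
\[
W(u)=\frac12|u|^4-\frac23\sum_{i=1}^N u_i^3+\frac16,\qquad u_i\ge0,\quad \sum_{i=1}^N u_i=1 .
\]
For every dimension, every number of phases and arbitrary initial data of bounded energy, we prove that the energy measures subconverge, for all times, to an integral Brakke flow. No convergence of energies and no regularity of the limit are assumed. In particular, critical points of bounded energy subconverge to stationary integral varifolds. The proof rests on a sharp substitute for Modica's inequality,
\[
\e^2\sum_{i=1}^N\frac{|\na u_i|^2}{u_i}\le 1-|u|^2+\text{an exponentially small error},
\]
which comes from the algebraic structure that Geng used to calibrate the planar triple junction.
\end{abstract}

\keywords{Allen-Cahn system, multiphase mean curvature flow, Brakke flow, Modica inequality, monotonicity formula}
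\maketitle

\section{Introduction}

This paper concerns the limit $\e\to0$ of the parabolic Allen-Cahn system
\begin{equation}\label{AC}
\pa_t u=\Delta u-\e^{-2}W_u(u),\qquad u:\T^n\times[0,\infty)\to\Sigma .
\end{equation}
Here $n,N\ge2$, $\T^n=\R^n/\mathbb Z^n$, and $\Sigma=\{u\in\R^N: u_i\ge0,\ \sum_iu_i=1\}$ is the simplex of volume fractions of $N$ phases. The potential is
\begin{equation}\label{W}
W(u)=\frac12|u|^4-\frac23\sum_{i=1}^Nu_i^3+\frac16,
\end{equation}
so that in components the system reads
\begin{equation}\label{ACi}
\pa_tu_i=\Delta u_i+2\e^{-2}u_i\,(u_i-|u|^2).
\end{equation}
The potential has the following properties.
\begin{enumerate}
\item[(P1).] On $\Sigma$,
\[
W(u)=\sum_iu_i^2(1-u_i)^2+4\sum_{i<j<k<l}u_iu_ju_ku_l .
\]
Its zeros are the vertices $a_1,\dots,a_N$ of $\Sigma$. Any two of them are joined, along an edge of $\Sigma$, by a heteroclinic connection of energy $\sigma=\sqrt2/3$.
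\item[(P2).] For $N=3$, $W$ is the usual sum of three double wells. After mapping $\Sigma$ affinely onto the triangle spanned by the cube roots of unity, $\frac92W$ becomes the triple-well potential $|v|^4+2v_1v_2^2-\frac23v_1^3-|v|^2+\frac23$ of \cite{Geng}.
\end{enumerate}
Potentials of this form are used in phase-field models with equal surface tensions, see \cite{BL,BM}. We write
\[
e_\e=\frac\e2|\na u|^2+\frac{W(u)}\e,\qquad \xi_\e=\frac\e2|\na u|^2-\frac{W(u)}\e
\]
for the energy density and the discrepancy. The limit will be a mean curvature flow in the sense of Brakke \cite{Brakke}.

\begin{definition}
A family $\{\nu_t\}_{t\ge0}$ of finite Radon measures on $\T^n$ is an \emph{integral Brakke flow} if for a.e.\ $t$ the measure $\nu_t$ is the weight of an integral $(n-1)$-varifold with generalized mean curvature $H$, if $\int_0^\infty\!\int|H|^2d\nu_t\,dt<\infty$, and if
\begin{equation}\label{brakke}
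\int\phi\,d\nu_t\Big|_{t=t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\pa_t\phi-\phi|H|^2+H\cdot\na\phi\big)\,d\nu_t\,dt
\end{equation}
for all $0\le t_1<t_2$ and all nonnegative $\phi\in C^1(\T^n\times[0,\infty))$.
\end{definition}

The main result is the following.

\begin{theorem}\label{main}
Let $\e_k\to0$, and let $u^k$ solve \eqref{AC}, \eqref{W} with $\e=\e_k$ and initial data in $H^1(\T^n;\Sigma)$. Set $\mu^k_t=e_{\e_k}(\cdot,t)\,dx$ and assume that $\mu_0^k(\T^n)\le E_0$ for all $k$. Then the following hold along a subsequence.
\begin{itemize}
\item[1.] Brakke flow. For every $t\ge0$, $\mu^k_t\rightharpoonup\mu_t$, and $\{\sigma^{-1}\mu_t\}_{t\ge0}$ is an integral Brakke flow.
\item[2.] Equipartition. For every $T>0$,
\[
\int_0^T\!\!\int_{\T^n}\Big(|\xi_{\e_k}|+\frac1{\e_k}\sum_{i<j<l}u^k_iu^k_ju^k_l\Big)\,dx\,dt\to0 .
\]
\item[3.] Phases. There are partitions $\{\Omega_i(t)\}_{i=1}^N$ of $\T^n$ such that $u^k\to\sum_ia_i\mathbf 1_{\Omega_i(t)}$ in $C([0,T];L^1)$ for every $T$, and for all $s,t\ge0$,
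\[
\frac\sigma2\sum_i|D\mathbf 1_{\Omega_i(t)}|\le\mu_t,\qquad \sum_i|\Omega_i(t)\triangle\Omega_i(s)|\le 6E_0|t-s|^{1/2}.
\]
\end{itemize}
\end{theorem}

\begin{rmk}
Any partition into sets of finite perimeter can be prescribed at $t=0$, by mollifying it at scale $\e_k$. Part 3 then prevents the flow from vanishing instantly. As in the scalar theory, multiplicities larger than one are not excluded. The theorem is specific to the potential \eqref{W}, and we make no claim about general multi-well potentials.
\end{rmk}

For two phases the limit is well understood. Evans-Soner-Souganidis \cite{ESS} proved convergence to the level set flow. Ilmanen \cite{Ilmanen} proved convergence to a Brakke flow, Soner \cite{Soner} treated general initial data, and Tonegawa \cite{Tonegawa} proved integrality. The corresponding theorem for critical points is due to Hutchinson-Tonegawa \cite{HT}. The varifold results all depend on a version of Modica's inequality $\xi_\e\le0$ \cite{Modica}, which yields a diffuse form of Huisken's monotonicity formula \cite{Huisken}.

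Much less is known for three or more phases. Minimizers converge to minimal partitions \cite{Baldo}, and there is a growing theory of entire minimizing junctions, see \cite{Geng,AFG} and the references there. For the evolution, Bronsard-Reitich \cite{BR} derived multiphase mean curvature flow by formal asymptotics in 1993. Laux-Simon \cite{LS} proved convergence to a distributional solution, under the hypothesis that the time-integrated energies converge to the perimeter of the limit. Fischer-Marveggio \cite{FM} obtained a rate of convergence in dimensions two and three, for a class of potentials and well-prepared data, as long as a strong solution exists. Multiphase Brakke flows have been constructed by a different approximation in \cite{KT,ST}.

The obstacle is that Modica's inequality fails for general systems \cite{Smyrnelis}. The monotonicity formula that survives \cite{Alikakos} has the scaling of codimension two, which is too weak for interfaces. Bethuel \cite{Bethuel} nevertheless proved that the energy of critical points concentrates on a rectifiable set when $n=2$. His work also shows that equipartition cannot be expected for all potentials. We are thus left with the following question: \emph{for a standard potential with at least three wells, does the Allen-Cahn system converge to mean curvature flow past singularities, with no hypothesis on the limit?} Theorem \ref{main} shows that it does. We are not aware of an earlier result of this kind for a potential producing triple junctions, even in the plane.

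Our starting point is Geng's classification \cite{Geng} of planar minimizers for the triple well in (P2). He found a matrix field $\cN$ with $W=\frac12|\cN|^2+\frac13\det\cN$, and showed that, up to divergences, the energy density controls the defect in the first-order system $\na u=\cN(u)$. In the variables $u_i$, and for any $N$, this field is the covariance matrix
\begin{equation}\label{N}
\cN(u)=\diag(u)-u\otimes u .
\end{equation}
The first-order system is solved by the junction $u_i=e^{x_i}/\sum_je^{x_j}$, which is also known in the physics literature \cite{KS,EKNS}.

To see how $\cN$ helps when there is no minimality, let $\e=1$ and let $Y$ be the $N\times n$ matrix with rows $\na\log u_i$. Then $\na u=\cN Y$. A form of the first-order system that is insensitive to rotations of $x$ is $B=\cN$, where
\[
B=\cN^{1/2}YY^T\cN^{1/2}.
\]
The trace of the defect is
\[
P=\tr(B-\cN)=\sum_i\frac{|\na u_i|^2}{u_i}-(1-|u|^2).
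\]
For $N=2$, the inequality $P\le0$ is exactly Modica's. For every $N$, we show that
\[
(\pa_t-\Delta+2|u|^2)P\le-2|B-\cN|^2 .
\]
The square of the defect thus appears with the right sign for the maximum principle. When $N\ge3$, the bound $P\le0$ does not give a sign to the discrepancy. However, as in a calibration argument, it does so after an explicit divergence is subtracted. The error this causes in the monotonicity formula is absorbed by the dissipation.

Section \ref{sec:pre} collects the algebra of $\cN$, the energy identities and two theorems of Allard. Section \ref{sec:mono} contains the new estimates. In Section \ref{sec:proof} we pass to the limit, following the outline of \cite{Ilmanen} for Brakke's inequality and using the method of \cite{Allard86} for integrality.

\section{Preliminaries}\label{sec:pre}

Constants $c,C>0$ depend only on $n$ and $N$ unless stated otherwise. Functions and measures on $\T^n$ are identified with their periodic lifts to $\R^n$.

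\subsection{The matrix field $\cN$.}
Let $S_j$ be the $j$-th elementary symmetric polynomial. When no argument is shown it is evaluated at $u\in\Sigma$. Put
\[
\ell=1-|u|^2=2S_2=\tr\cN\in[0,1].
\]
Newton's identities give (P1), as well as
\begin{equation}\label{newton}
\sum_iu_i^3=1-\frac32\ell+3S_3,\qquad W=\frac12\ell^2-2S_3 .
\end{equation}
The matrix $\cN$ is positive semidefinite. Let $\kappa=(\kappa_1,\dots,\kappa_N)$ be its eigenvalues, with orthonormal eigenvectors $v_a$, and let $\hat\kappa_a$ be the list $\kappa$ with $\kappa_a$ removed. Given an $N\times n$ matrix $Y$ with rows $k_i$, define
\[
b_a=\kappa_a|Y^Tv_a|^2\ge0,\qquad \Gamma_j=\sum_{|A|=j}u_A\sum_{\{i,l\}\subset A}|k_i-k_l|^2 ,
\]
where $A\subset\{1,\dots,N\}$ and $u_A=\prod_{i\in A}u_i$.

\begin{lemma}\label{lem:alg}
We have $S_j(\kappa)=(j+1)S_{j+1}$ and $\Gamma_{j+2}=\sum_ab_aS_j(\hat\kappa_a)$ for all $j\ge0$.
\end{lemma}

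\begin{proof}
For $z>0$ let $w_i=u_i/(1+zu_i)$ and $M=\sum_iw_i$. The formula for the determinant of a rank-one perturbation gives
\[
\det(\Id+z\cN)=\Big(1-\sum_i\frac{zu_i^2}{1+zu_i}\Big)\prod_i(1+zu_i)=M\prod_i(1+zu_i).
\]
The right side is $\frac{d}{dz}\prod_i(1+zu_i)$, which proves the first claim.

For $f\in\R^N$, the vector $p=\cN(\Id+z\cN)^{-1}f$ solves $p=\cN(f-zp)$. Hence $p_i=w_i(f_i-c)$, with $c$ fixed by $\sum_ip_i=0$, and so $f\cdot p=M^{-1}\sum_{i<l}w_iw_l(f_i-f_l)^2$. We multiply by the determinant and sum over the columns $f$ of $Y$ to get
\[
\sum_ab_a\prod_{a'\ne a}(1+z\kappa_{a'})=\sum_{i<l}u_iu_l|k_i-k_l|^2\prod_{j\ne i,l}(1+zu_j).
\]
The second claim follows by comparing coefficients.
\end{proof}

In particular $W=\frac12|\cN|^2+\frac13S_2(\kappa)$, which for $N=3$ is Geng's identity. Also $6S_3=2S_2(\kappa)\le\ell^2$, and therefore
\begin{equation}\label{Wl}
S_3\le\frac{\ell^2}6\le W\le\frac{\ell^2}2\qquad\text{on }\Sigma .
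\end{equation}

\subsection{Energy identities.}
By \eqref{ACi}, each $u_i$ solves a linear homogeneous parabolic equation, and so does $1-\sum_iu_i$. Hence initial data in $H^1(\T^n;\Sigma)$ give a global solution with values in $\Sigma$, continuous in $H^1$ and smooth for $t>0$. Each component is either identically zero or positive for $t>0$. Zero components can be discarded, since this leaves the same system with fewer phases. We therefore assume $u_i>0$, and ignore the trivial case of a single phase. Interior parabolic estimates give
\begin{equation}\label{C2}
\e|\na u|+\e^2|D^2u|\le C\qquad\text{for }t\ge\e^2 .
\end{equation}

Let $h_\e=-\e\na u^T\pa_tu\in\R^n$. Differentiation and \eqref{AC} yield the stress identity
\begin{equation}\label{stress}
\dv\big(e_\e\Id-\e\na u^T\na u\big)=h_\e
\end{equation}
and, for $\phi\in C^1$,
\begin{equation}\label{energy}
\frac d{dt}\int\phi\,e_\e\,dx=\int\big(e_\e\pa_t\phi-\e\phi|\pa_tu|^2+h_\e\cdot\na\phi\big)\,dx .
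\end{equation}
If the initial energy is at most $E_0$, the choice $\phi=1$ gives
\begin{equation}\label{diss}
\int_{\T^n}e_\e(\cdot,t)\,dx+\int_0^t\!\!\int_{\T^n}\e|\pa_tu|^2\le E_0 .
\end{equation}

\subsection{Two theorems of Allard.}
We refer to \cite{Simon} for varifolds.

\begin{proposition}[{\cite[5.5(1)]{Allard72}}]\label{prop:rect}
Let $V$ be an $(n-1)$-varifold with locally bounded first variation. If $\limsup_{r\to0}r^{1-n}\|V\|(B_r(x))>0$ for $\|V\|$-a.e.\ $x$, then $V$ is rectifiable.
\end{proposition}

The next statement is the strong constancy lemma; see also \cite{GT} for this form.

\begin{proposition}[\cite{Allard86}]\label{prop:const}
Let $U\subset\R^d$ be an open cube and let $f_k\ge0$ be bounded in $L^1(U)$. Suppose that $\na f_k=\dv G_k$, with matrix fields $G_k\to0$ in $L^1(U)$. Then a subsequence of $f_k$ converges to a constant in $L^1_{loc}(U)$.
\end{proposition}

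One may add to $\dv G_k$ a vector field that tends to zero in $L^1(U)$, since integration in $x_1$ turns it into such a divergence.

\section{A gradient estimate and a monotonicity formula}\label{sec:mono}

In this section $u$ is a solution of \eqref{AC} and $t>0$. We set
\[
P=\e^2\sum_i\frac{|\na u_i|^2}{u_i}-\ell,\qquad \zeta_\e=|\xi_\e|+\frac{S_3}\e,\qquad \eta_\e(t)=\frac1{e^{2t/(N\e^2)}-1},
\]
and $\cL=\Delta-\pa_t$. We use Lemma \ref{lem:alg} with $k_i=\e\na\log u_i$. Since $\sum_iu_ik_i=0$, we have $\e\na u=\cN Y$. Consequently
\begin{equation}\label{b}
\sum_ab_a=\ell+P,\qquad \e^2|\na u|^2=\sum_a\kappa_ab_a\le\ell(\ell+P).
\end{equation}
From \eqref{ACi} and \eqref{newton} we also obtain
\begin{equation}\label{Ll}
\e^2\cL\ell=-2\e^2|\na u|^2+4\Big(\sum_iu_i^3-|u|^4\Big)=-2\e^2|\na u|^2+2\ell-4\ell^2+12S_3 .
\end{equation}

\begin{proposition}\label{prop:P}
Every solution satisfies $P\le\eta_\e(t)$ on $\T^n\times(0,\infty)$.
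\end{proposition}

\begin{proof}
Rescaling the torus, we take $\e=1$. Let $y_i=\log u_i$, $I=\sum_iu_i|\na y_i|^2$ and $f_i=2(u_i-|u|^2)$. As $(\pa_t-\Delta)u_i=f_iu_i$, the classical computation for the Fisher information (compare \cite{Hamilton}) gives
\[
(\pa_t-\Delta)\big(u_i|\na y_i|^2\big)=-2u_i|D^2y_i|^2+2\na u_i\cdot\na f_i+f_iu_i|\na y_i|^2 .
\]
We sum over $i$ and use $\sum_i\na u_i=0$:
\[
(\pa_t-\Delta)I=-2\sum_iu_i|D^2y_i|^2+6|\na u|^2-2|u|^2I .
\]
Now $P=I-\ell$ and $|\cN|^2=|u|^2-2\sum_iu_i^3+|u|^4$. Together with \eqref{Ll} this gives
\[
(\pa_t-\Delta+2|u|^2)P=-2\sum_iu_i|D^2y_i|^2+4|\na u|^2-2|\cN|^2 .
\]

Let $G=\sum_iu_i\na y_i\otimes\na y_i=Y^T\cN Y$. Differentiating $\sum_iu_i=1$ twice shows that $\sum_iu_iD^2y_i=-G$, and hence
\[
\sum_iu_i|D^2y_i|^2=|G|^2+\sum_iu_i|D^2y_i+G|^2 .
\]
The matrix $B=\cN^{1/2}YY^T\cN^{1/2}$ satisfies $|B|=|G|$ and $\tr(\cN B)=|\cN Y|^2=|\na u|^2$. The terms therefore form a complete square:
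\begin{equation}\label{key}
(\pa_t-\Delta+2|u|^2)P=-2|B-\cN|^2-2\sum_iu_i|D^2y_i+G|^2 .
\end{equation}

We have $\tr(B-\cN)=P$ and $|u|^2\ge1/N$. So $(\pa_t-\Delta)P\le-\frac2N(P+P^2)$ wherever $P\ge0$. The function $\eta_1$ solves $\eta'=-\frac2N(\eta+\eta^2)$ and blows up at $0$. The maximum principle gives $P\le\eta_1(t-t_0)$ for $t>t_0>0$, and we let $t_0\to0$.
\end{proof}

\begin{rmk}
The term $\ell$ in this estimate is optimal at every interior point of $\Sigma$, because $P\equiv0$ for the stationary solution $u_i=e^{x_i/\e}/\sum_je^{x_j/\e}$ on $\R^N$.
\end{rmk}

By \eqref{newton} and \eqref{b},
\begin{equation}\label{crude}
2\e\xi_\e=\e^2|\na u|^2-\ell^2+4S_3\le4S_3+P_+ .
\end{equation}
This permits positive discrepancy where three phases overlap. We now show that it is dominated by a divergence.

\begin{proposition}\label{prop:X}
There are $c_0>0$ and a smooth map $X:\Sigma\to\R^N$ with $|X|^2\le CW$ such that every solution satisfies
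\begin{equation}\label{calib}
\xi_\e+c_0\zeta_\e\le\e\dv\big(\na u^TX(u)\big)-\e X(u)\cdot\pa_tu+\frac C\e P_+ .
\end{equation}
\end{proposition}

\begin{proof}
Again take $\e=1$. Define
\[
m=1+4\ell,\qquad X_0=\frac3m\na_uS_3-\frac{24S_3}{m^2}\na_u\ell,\qquad \mathcal D=\dv(\na u^TX_0)-X_0\cdot\pa_tu .
\]
Since $0\le\pa_{u_i}S_3\le S_2$, \eqref{Wl} gives $|X_0|^2\le C\ell^2\le CW$. We claim that, for some $c_1>0$,
\begin{equation}\label{claim}
\mathcal D-2\xi_1\ge c_1S_3-CP_+ .
\end{equation}
Assuming this, \eqref{crude} gives
\[
\zeta_1\le-\xi_1+5S_3+P_+\le-\Big(1+\frac{10}{c_1}\Big)\xi_1+\frac5{c_1}\mathcal D+CP_+ ,
\]
which is \eqref{calib} with $c_0=c_1/(c_1+10)$ and $X=5X_0/(c_1+10)$. We prove \eqref{claim} in three steps.

\begin{step}
A lower bound that is affine in $b=(b_a)$. By the chain rule,
\begin{equation}\label{D}
\frac m3\mathcal D=\cL S_3-\frac{8S_3}m\cL\ell-\frac{12}m\na S_3\cdot\na\ell+\frac{64S_3}{m^2}|\na\ell|^2 .
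\end{equation}
Put $K_A=\sum_{i\in A}k_i$, so that $\na S_3=\sum_{|A|=3}u_AK_A$. For $|A|=3$, equation \eqref{ACi} gives
\[
\cL u_A=u_A\Big(2\sum_{\{i,l\}\subset A}k_i\cdot k_l+6(1-\ell)-2\sum_{i\in A}u_i\Big),
\]
and the first term in the bracket equals $\frac23|K_A|^2-\frac13\sum_{\{i,l\}\subset A}|k_i-k_l|^2$. Moreover $\sum_{|A|=3}u_A\sum_{j\notin A}u_j=4S_4$. Hence
\[
\cL S_3=\frac23\sum_{|A|=3}u_A|K_A|^2-\frac13\Gamma_3+(4-6\ell)S_3+8S_4 .
\]
With $\beta=9\na\ell/m$, the first term here and the last two terms of \eqref{D} add up to
\[
\frac23\sum_{|A|=3}u_A|K_A-\beta|^2+\frac{10S_3}{m^2}|\na\ell|^2 .
\]
Multiplying the summand indexed by $A$ by $\sum_{j\notin A}u_j\le1$, we find
\[
\sum_{|A|=3}u_A|K_A-\beta|^2\ge\sum_{|A'|=4}u_{A'}\sum_{j\in A'}|K_{A'}-\beta-k_j|^2\ge\frac14\Gamma_4 .
\]
We insert these facts and \eqref{Ll} into \eqref{D}. The result is $\frac{m^2}3(\mathcal D-2\xi_1)\ge R$, where
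\begin{align*}
R={}&m\Big(\frac16\Gamma_4-\frac13\Gamma_3+(4-6\ell)S_3+8S_4\Big)\\
&+16S_3\big(|\na u|^2-\ell+2\ell^2-6S_3\big)+\frac{m^2}3\big(\ell^2-4S_3-|\na u|^2\big).
\end{align*}
Fix the value of $u$. By Lemma \ref{lem:alg} and \eqref{b}, $R$ is an affine function of $b$ with bounded coefficients. The actual vector $b$ lies within distance $P_+$ of the simplex $\{b_a\ge0,\ \sum_ab_a\le\ell\}$. Since $1\le m\le5$, it suffices to prove $R\ge cS_3$ at the vertices of this simplex.
\end{step}

\begin{step}
The vertex $b=0$. Here $\Gamma_3$, $\Gamma_4$ and $|\na u|^2$ vanish. Using $6S_3\le\ell^2$ we get
\[
R\ge S_3\Big(m(4-6\ell)-16\ell+16\ell^2+\frac23m^2\Big)=\frac{S_3}3(14-2\ell+8\ell^2)\ge4S_3 .
\]
\end{step}

\begin{step}
The vertex with $b_a=\ell$ and all other entries zero. Define $y$, $q$ and $V$ by
\[
S_1(\hat\kappa_a)=\ell y,\qquad S_2(\hat\kappa_a)=\ell^2q,\qquad V=y(1-y)+q .
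\]
Then $0\le y\le1$ and $0\le q\le y^2/2$. By Lemma \ref{lem:alg} and \eqref{b},
\[
|\na u|^2=\ell^2(1-y),\qquad \Gamma_3=\ell^2y,\qquad \Gamma_4=\ell^3q,\qquad 3S_3=\ell^2V .
\]
The sum of the cubes of the entries of $\hat\kappa_a$ is nonnegative, so Newton's identity gives $S_3(\hat\kappa_a)\ge\ell^3(yq-y^3/3)$. Thus
\[
4S_4=\kappa_aS_2(\hat\kappa_a)+S_3(\hat\kappa_a)\ge\ell^3(q-y^3/3).
\]
Substituting and collecting powers of $\ell$, we obtain $9R/\ell^2\ge Q$, where
\[
Q=8V+\ell(F-50V)+\ell^2\big(4F+8V-48V(y+2V)\big),\qquad F=12y-6y^3+\frac{39}2q .
\]
It remains to prove $Q\ge cV$. The function $Q-cV$ is concave in $q$, so only the two endpoints need to be checked.

If $q=0$, then $y+2V=3y-2y^2$ and $F-V(12+12y+6y^2)=6y^4\ge0$. Therefore
\[
Q\ge V\big[8-(38-12y)\ell+(56-96y+120y^2)\ell^2\big].
\]
As a polynomial in $\ell$, the bracket has discriminant $-12(29-180y+308y^2)$. This is negative because $180^2<4\cdot29\cdot308$.

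If $q=y^2/2$, then $y+2V=3y-y^2$ and $F-V(12+15y+3y^2)=\frac34y^2(1-2y+2y^2)\ge0$. Therefore
\[
Q\ge V\big[8-(38-15y-3y^2)\ell+(56-84y+60y^2)\ell^2\big].
\]
The discriminant is now
\[
-348+1548y-1923y^2+90y^3+9y^4\le-12(29-129y+152y^2),
\]
which is negative because $129^2<4\cdot29\cdot152$.

Both brackets are therefore positive for $(y,\ell)\in[0,1]^2$, and by compactness they have a positive lower bound. This proves \eqref{claim}.\qedhere
\end{step}
\end{proof}

For $y\in\R^n$ and $t<s$, write $\tau=s-t$ and
\[
\rho=\rho_{y,s}(x,t)=(4\pi\tau)^{-\frac{n-1}2}e^{-\frac{|x-y|^2}{4\tau}},\qquad \Theta(t)=\int_{\R^n}\rho\,e_\e\,dx .
\]

\begin{proposition}\label{prop:mono}
For $0<t<s$,
\begin{equation}\label{mono0}
\Theta'(t)+\frac{c_0}{2\tau}\int\rho\,\zeta_\e\,dx\le\frac{C\e^2}{\tau^2}\Theta(t)+\frac{C\eta_\e(t)}{\e\sqrt\tau}.
\end{equation}
Consequently, for $0<t_1<t_2\le s-\e^2$,
\begin{equation}\label{mono}
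\Theta(t_2)+\int_{t_1}^{t_2}\!\!\int\frac\rho\tau\,\zeta_\e\,dx\,dt\le C\Theta(t_1)+C\sqrt s\,\frac{\eta_\e(t_1)}\e .
\end{equation}
\end{proposition}

\begin{proof}
Let $Z=\pa_tu+\na u\,\na\rho/\rho\in\R^N$. Identity \eqref{energy} can be written as
\[
\Theta'=\int\Big(e_\e\pa_t\rho-\e\rho|Z|^2-h_\e\cdot\na\rho+\e\frac{|\na u\,\na\rho|^2}\rho\Big).
\]
We integrate the third term by parts using \eqref{stress}. Since
\[
D^2\rho=\frac{\na\rho\otimes\na\rho}\rho-\frac\rho{2\tau}\Id,\qquad \pa_t\rho+\Delta\rho=-\frac\rho{2\tau},
\]
we arrive at the vector version of the identity of \cite{Ilmanen},
\[
\Theta'=-\int\e\rho|Z|^2+\frac1{2\tau}\int\rho\,\xi_\e .
\]
Now apply \eqref{calib}. After an integration by parts, the two terms containing $X$ contribute
\[
-\frac\e{2\tau}\int\rho\,X\cdot Z\le\int\e\rho|Z|^2+\frac\e{16\tau^2}\int\rho|X|^2\le\int\e\rho|Z|^2+\frac{C\e^2}{\tau^2}\Theta .
\]
Proposition \ref{prop:P} and $\int\rho\,dx=\sqrt{4\pi\tau}$ then give \eqref{mono0}. To deduce \eqref{mono}, multiply by $e^{-C\e^2/\tau}$ and integrate. This factor lies in $[e^{-C},1]$ when $\tau\ge\e^2$.
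\end{proof}

The last estimate of this section says that little energy is stored near the wells.

\begin{lemma}\label{lem:wells}
Suppose that $P\le\eta$ at some time, where $0\le\eta\le\frac12$. Then at that time, for all $\delta>0$ and $0\le\phi\in C^1_c(\R^n)$,
\[
\int_{\{\ell\le\delta\}}\phi\,e_\e\le36\delta\int\phi\,e_\e+C\e\int\big((\phi+|\na\phi|)e_\e+\phi\,\e|\pa_tu|^2\big)+\frac\eta\e\int\phi .
\]
\end{lemma}

\begin{proof}
By \eqref{Wl}, \eqref{b} and \eqref{Ll}, we have $\e e_\e\le\ell^2+\eta$ and $\e^2\cL\ell\ge\ell-6\ell^2$. Multiply the second inequality by $\phi\psi/\e$, where $\psi=\min\{\ell,\delta\}$, and integrate by parts. As $\na\psi\cdot\na\ell\ge0$,
\[
\int_{\{\ell\le\delta\}}\phi\frac{\ell^2}\e\le6\delta\int\phi\frac{\ell^2}\e+2\e\int\ell\,\big(|\na\phi||\na u|+\phi|\pa_tu|\big).
\]
The lemma follows from $\ell^2/\e\le6e_\e$ and Young's inequality.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

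Let $u^k$ be as in Theorem \ref{main}. We abbreviate $e_k=e_{\e_k}$, and likewise $\xi_k,\zeta_k,h_k$. Subsequences are not relabeled. Note that $\eta_{\e_k}(t)/\e_k\to0$ uniformly for $t$ bounded away from zero.

If $\phi\in C^1(\T^n)$ is positive, then \eqref{energy} and Young's inequality give $\frac d{dt}\int\phi\,d\mu^k_t\le C(\phi)E_0$. We apply Helly's theorem to a countable dense family of such $\phi$. This yields a subsequence with $\mu^k_t\rightharpoonup\mu_t$ for every $t\ge0$. Let $d\mu=d\mu_t\,dt$ on $\T^n\times(0,\infty)$.

\begin{lemma}\label{lem:density}
Let $0<T_1<T_2$. There are $\Lambda,L\ge1$ and $c>0$, depending also on $T_1,T_2,E_0$, such that
\begin{equation}\label{upper}
\mu_t(B_r(y))\le\Lambda r^{n-1}(1+r)\qquad\text{for all }y,\ r>0,\ t\in[T_1,T_2],
\end{equation}
and
\begin{equation}\label{lower}
\mu_t\big(B_{L\sqrt{s-t}}(y)\big)\ge c(s-t)^{\frac{n-1}2}\qquad\text{if }(y,s)\in\spt\mu,\ T_1\le t<s\le T_2 .
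\end{equation}
\end{lemma}

\begin{proof}
For $r\le1$, use \eqref{mono} with $t_1=T_1/2$, $t_2=t$ and $s=t+r^2$. Since $\Theta(t_1)\le C(T_1,T_2)E_0$, this gives \eqref{upper}. The case $r>1$ follows by periodicity.

Let $(y,s)\in\spt\mu$ and $\delta_0=1/72$. Suppose that $\ell(u^k)\le\delta_0$ on a fixed neighborhood of $(y,s)$ for all large $k$. Integrating Lemma \ref{lem:wells} in time and using \eqref{diss}, we would find that $\mu$ vanishes near $(y,s)$. Hence, along a subsequence, there are points $(y_k,s_k)\to(y,s)$ at which $\ell(u^k)>\delta_0$.

By \eqref{C2} and \eqref{Wl}, $e_k(\cdot,s_k)\ge c/\e_k$ on $B_{c\e_k}(y_k)$. Thus $\int\rho_{y_k,s_k+\e_k^2}\,d\mu^k_{s_k}\ge c$. We apply \eqref{mono} between the times $t$ and $s_k$ and let $k\to\infty$, obtaining $\int\rho_{y,s}\,d\mu_t\ge c$. By \eqref{upper}, the part of this integral outside $B_{L\sqrt{s-t}}(y)$ is at most
\[
C(T_2)\Lambda\sum_{j\ge0}(2^jL)^ne^{-4^{j-1}L^2}.
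\]
This is less than $c/2$ for large $L$, and \eqref{lower} follows.
\end{proof}

\begin{proposition}\label{prop:equi}
For every $T>0$, $\zeta_k\to0$ in $L^1(\T^n\times(0,T))$.
\end{proposition}

\begin{proof}
By \eqref{Wl}, $0\le\zeta_k\le2e_k$. So any weak limit of $\zeta_k\,dx\,dt$ has the form $f\mu$ with $0\le f\le2$, and it suffices to show that $f=0$ $\mu$-a.e. Passing to the limit in \eqref{mono}, we get
\begin{equation}\label{finite}
\int_{\R^n\times(s/2,s)}\frac{\rho_{y,s}}{s-t}\,f\,d\mu<\infty\qquad\text{for all }y\text{ and all }s>0 .
\end{equation}

For $(y,s)\in\spt\mu$ let $Q_r=B_r(y)\times(s-r^2,s+r^2)$. Lemma \ref{lem:density} shows that $\mu(Q_r)$ is comparable to $r^{n+1}$ for small $r$, locally uniformly in $(y,s)$. Hence $\mu$ is locally doubling on its support for the parabolic metric, and $\mu$-a.e.\ point is a Lebesgue point of $f$ with respect to the sets $Q_r$ \cite[Chapter 1]{Heinonen}.

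Suppose that $f(y,s)>0$ at such a point. The set
\[
A_r=B_{2Lr}(y)\times(s-4r^2,s-r^2)\subset Q_{2Lr}
\]
has $\mu(A_r)\ge cr^{n+1}$ by \eqref{lower}. It follows that $\int_{A_r}f\,d\mu\ge\frac c2f(y,s)r^{n+1}$ for small $r$. On $A_r$ we have $\rho_{y,s}/(s-t)\ge c(L)r^{-n-1}$. The sets $A_{2^{-j}}$ are disjoint, so summing over $j$ contradicts \eqref{finite}.
\end{proof}

Pass to a subsequence with $\int\zeta_k(\cdot,t)\,dx\to0$ for a.e.\ $t$, and let $M_t=\{y:(y,t)\in\spt\mu\}$. We call $t>0$ \emph{good} if this convergence holds, if $\mu_t$ is concentrated on $M_t$, and if
\begin{equation}\label{good}
\sup_k\int_{\T^n}\e_k|\pa_tu^k(\cdot,t)|^2\,dx<\infty
\end{equation}
along some subsequence depending on $t$. Almost every $t$ is good, by Fubini's theorem, Fatou's lemma and \eqref{diss}. Define varifolds $V^k_t$ by
\[
\int\psi\,dV^k_t=\sum_i\int_{\{\na u^k_i\ne0\}}\psi\big(x,(\na u^k_i)^\perp\big)\,\e_k|\na u^k_i|^2\,dx .
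\]

\begin{lemma}\label{lem:rect}
Let $t$ be good. Then $\mu_t$ is the weight of a rectifiable varifold $V_t$ with generalized mean curvature $H\in L^2(\mu_t)$. Along any subsequence satisfying \eqref{good}, we have $V^k_t\rightharpoonup V_t$, $h_k\,dx\rightharpoonup H\mu_t$, and
\begin{equation}\label{lsc}
\int\phi|H|^2d\mu_t\le\liminf_k\int\e_k\phi|\pa_tu^k|^2dx\qquad\text{for }0\le\phi\in C(\T^n).
\end{equation}
\end{lemma}

\begin{proof}
Let $V$ be a subsequential limit of $V_t^k$. Since $\e_k|\na u^k|^2=e_k+\xi_k$, its weight is $\mu_t$. For a $C^1$ vector field $g$, identity \eqref{stress} gives
\[
\delta V^k_t(g)=-\int h_k\cdot g+\int\xi_k\dv g .
\]
The last term tends to zero. In addition,
\[
\Big|\int\phi\,h_k\cdot g\Big|^2\le\int\e_k\phi|\pa_tu^k|^2\int\phi|g|^2(e_k+\xi_k).
\]
Hence $\delta V=-H\mu_t$ for some $H\in L^2(\mu_t)$, with $h_k\,dx\rightharpoonup H\mu_t$, and \eqref{lsc} holds.

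For small $r$, take a maximal disjoint family of balls $B_{Lr}(y)$ with centers in $M_t$. By \eqref{lower}, each has $\mu_{t-r^2}$-measure at least $cr^{n-1}$, so there are at most $E_0r^{1-n}/c$ of them. The doubled balls cover $M_t$, and thus $\cH^{n-1}(M_t)<\infty$. The density theorem \cite[Theorem 3.2]{Simon} then shows that the points of $M_t$ where $\mu_t$ has zero upper $(n-1)$-density form a $\mu_t$-null set. By Proposition \ref{prop:rect}, $V$ is rectifiable. It is therefore determined by $\mu_t$ and does not depend on the subsequence.
\end{proof}

\begin{proposition}\label{prop:int}
For every good $t$, the varifold $\sigma^{-1}V_t$ is integral.
\end{proposition}

\begin{proof}
We work at the time $t$, along a subsequence satisfying \eqref{good}.
\setcounter{step}{0}

\begin{step}
Blow-up. We may assume that $\e_k|\pa_tu^k|^2dx\rightharpoonup\omega$, a finite measure. At $\mu_t$-a.e.\ point $y$, the varifold $V_t$ has a tangent plane with multiplicity $\theta\in(0,\infty)$, and $\omega(\overline B_r(y))=O(r^{n-1})$. Fix such a point, and rotate so that the plane is $\{x_n=0\}$. We must show that $\theta\in\sigma\mathbb Z$.

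Rescale parabolically around $(y,t)$ by a factor $r$. This replaces $\e_k$ by $\e_k/r$. It preserves \eqref{C2} and the upper bound on $P$, and it multiplies $\int\e|\pa_tu|^2dx$ over corresponding balls by $r^{3-n}$. Let $k\to\infty$, then $r\to0$, and take a diagonal sequence, again denoted by $u^k,\e_k$. Then $\e_k\to0$ and $\sup P_+/\e_k\to0$. Writing $x=(x',x_n)$, we also have
\begin{equation}\label{blow}
\begin{gathered}
e_k\,dx\rightharpoonup\theta\,\cH^{n-1}|_{\{x_n=0\}},\\
\e_k|\na'u^k|^2+\zeta_k+\e_k|\pa_tu^k|^2\to0\quad\text{in }L^1_{loc}(\R^n).
\end{gathered}
\end{equation}
The statement about $\na'u^k$ comes from the varifold convergence.
\end{step}

\begin{step}
Choice of a line. Take $\chi\in C_c^\infty((-2,2);[0,1])$ with $\chi=1$ on $[-1,1]$, and let $f_k(x')=\int\chi(x_n)e_k\,dx_n$. For $\alpha<n$, \eqref{stress} gives
\[
\pa_\alpha f_k=\sum_{\beta<n}\pa_\beta\int\chi\,\e_k\pa_\alpha u^k\cdot\pa_\beta u^k\,dx_n+\int\big(\chi h_{k,\alpha}-\chi'\e_k\pa_\alpha u^k\cdot\pa_nu^k\big)\,dx_n .
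\]
By \eqref{blow}, all the integrals on the right tend to zero in $L^1_{loc}(\R^{n-1})$. Since $f_k\rightharpoonup\theta$ as measures, Proposition \ref{prop:const} shows that $f_k\to\theta$ in $L^1_{loc}$.

Fix a small $\delta>0$. Lemma \ref{lem:wells} gives
\[
\limsup_k\int_{[-1,1]^n\cap\{\ell\le\delta\}}e_k\le C\theta\delta .
\]
By Chebyshev's inequality we can choose $x'_k\in[-1,1]^{n-1}$ so that, on the vertical line through $x_k'$,
\begin{equation}\label{line}
\begin{gathered}
\int_{-1}^1e_k\,dx_n\to\theta,\qquad \int_{\frac12<|x_n|<2}e_k\,dx_n\to0,\\
\int_{-2}^2\big(\e_k|\na'u^k|^2+\zeta_k\big)dx_n\to0,\qquad \int_{[-1,1]\cap\{\ell\le\delta\}}e_k\,dx_n\le C\theta\delta .
\end{gathered}
\end{equation}
\end{step}

\begin{step}
Counting transitions. Let $w_k(z)=u^k(x'_k,\e_kz)$. Consider any points $|z_k|\le1/\e_k$ with $\ell(w_k(z_k))>\delta$. By \eqref{C2}, a subsequence of $w_k(z_k+\cdot)$ converges in $C^1_{loc}(\R)$ to a curve $w$ with $\ell(w(0))\ge\delta$. By \eqref{line}, $S_3(w)=0$ and $|w'|^2=2W(w)$.

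The zero set of $S_3$ is the union of the edges of $\Sigma$. So, near $z=0$, we have $w=\lambda a_i+(1-\lambda)a_j$ with $0<\lambda<1$ and $|\lambda'|=\sqrt2\lambda(1-\lambda)$. As $\lambda'$ is continuous, it keeps its sign, and $\lambda$ does not reach $0$ or $1$ at any finite $z$. Thus $w$ is a complete heteroclinic connection, with energy
\[
2\sqrt2\int_0^1\lambda(1-\lambda)\,d\lambda=\sigma .
\]
Along it $\ell=2\lambda(1-\lambda)$. Hence $\{\ell(w)>\delta\}$ is a bounded interval, at whose endpoints $\ell(w)'\ne0$. The energy $\sigma_\delta$ on this interval depends only on $\delta$, and $\sigma_\delta\to\sigma$ as $\delta\to0$.

Since the points $z_k$ were arbitrary, every component of $\{\ell(w_k)>\delta\}$ that meets $\{|z|\le1/\e_k\}$ has bounded length and energy $\sigma_\delta+o(1)$, uniformly as $k\to\infty$. The number of these components is then bounded, and equals a fixed integer $j$ along a subsequence. From \eqref{line} we conclude that $|\theta-j\sigma_\delta|\le C\theta\delta$. Letting $\delta\to0$ gives $\theta\in\sigma\mathbb Z$.\qedhere
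\end{step}
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part 2 is Proposition \ref{prop:equi}.

For Part 1, Proposition \ref{prop:int} gives integrality. Moreover, \eqref{lsc}, \eqref{diss} and Fatou's lemma give $\int|H|^2d\mu\le E_0$. It is therefore enough to prove \eqref{brakke} for strictly positive $\phi$. Set
\[
J_k(t)=\int\big(\e_k\phi|\pa_tu^k|^2-h_k\cdot\na\phi\big)\,dx\ge\frac12\int\e_k\phi|\pa_tu^k|^2dx-C(\phi)E_0 .
\]
Let $t$ be good. If $\liminf_kJ_k(t)$ is finite, then a subsequence that attains it satisfies \eqref{good}. So Lemma \ref{lem:rect} yields in all cases
\[
\liminf_kJ_k(t)\ge\int\big(\phi|H|^2-H\cdot\na\phi\big)\,d\mu_t .
\]
We integrate \eqref{energy} over $[t_1,t_2]$ and apply Fatou's lemma to obtain \eqref{brakke}.

For Part 3, let $\Phi(\lambda)=\sqrt2\int_0^\lambda r(1-r)\,dr$, so that $\Phi(1)=\sigma/2$. By (P1) and \eqref{diss},
\[
\sum_i|\na\Phi(u^k_i)|\le e_k,\qquad \sum_i\int_s^t\!\!\int_{\T^n}|\pa_t\Phi(u^k_i)|\le\int_s^t\!\!\int_{\T^n}\sqrt{2W}\,|\pa_tu^k|\le\sqrt2E_0|t-s|^{1/2}.
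\]
Compactness in $BV$ and the Arzel\`a-Ascoli theorem show that $\Phi(u^k_i)$ subconverges in $C([0,T];L^1)$ for every $T$. So does $u^k_i$, because $\Phi$ is strictly increasing on $[0,1]$. Since $\int W(u^k)\,dx\le\e_kE_0$, the limit takes values in $\{a_1,\dots,a_N\}$. The two inequalities of Part 3 are the limits of the two above.
\end{proof}

Applied to stationary solutions, the theorem extends the result of \cite{HT}, on the torus, to $N$ phases.

\begin{corol}
Let $\e_k\to0$ and let $u^k:\T^n\to\{u\in\R^N:\sum_iu_i=1\}$ be smooth solutions of $\e_k^2\Delta u=W_u(u)$ with uniformly bounded energy. Then $\xi_{\e_k}\to0$ in $L^1(\T^n)$, and a subsequence of $\sigma^{-1}e_{\e_k}\,dx$ converges to the weight of a stationary integral $(n-1)$-varifold.
\end{corol}

\begin{proof}
At a negative minimum of $u_i$ we would have $\e_k^2\Delta u_i=2u_i(|u|^2-u_i)<0$, which is impossible. So $u^k$ takes values in $\Sigma$, and Theorem \ref{main} applies. Since $h_k=0$, Lemma \ref{lem:rect} gives $H=0$.
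\end{proof}

\end{document}
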